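\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\St}{St}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\DD}{\mathcal{D}}

\begin{document}
\title{Approximation Schemes for Steiner Forest on Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the \emph{Steiner forest} problem has a polynomial-time approximation scheme on every class of graphs that excludes a fixed minor. The scheme is deterministic and efficient: it runs in time $2^{\mathrm{poly}(1/\eps)}\mathrm{poly}(n)$. Unless $\mathrm{P}=\mathrm{NP}$, no other minor-closed class admits an approximation scheme. Polynomial-time schemes for Steiner forest were previously known on graphs of bounded genus or bounded treewidth. Our result is new even for \emph{Steiner tree}, where the known scheme for minor-free graphs is randomized and has $1/\eps$ in the exponent of $n$.

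The main ingredient is a spanner. Every tree $T$ in a minor-free graph extends to a subgraph, only $\mathrm{poly}(1/\eps)$ times longer, that contains a $(1+\eps)$-approximate Steiner tree for every subset of $V(T)$. Our construction takes time polynomial in $1/\eps$, so it also gives polynomial kernels for Steiner tree and Steiner forest on minor-free graphs.
\end{abstract}

\section{Introduction}

An instance of the Steiner forest problem consists of an $n$-vertex graph $G$ with nonnegative edge lengths $\ell$ and a set $\DD$ of vertex pairs, called \emph{demands}. We seek a shortest subgraph in which the two vertices of each demand are connected, and write $\OPT_\DD(G)$ for its length. Agrawal, Klein and Ravi~\cite{AKR} gave a $2$-approximation, and this factor was improved only recently~\cite{AGHJM}. The special case of Steiner tree is already APX-hard~\cite{BernP}, so a polynomial-time approximation scheme (PTAS) requires some restriction on the graph.

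Borradaile, Klein and Mathieu~\cite{BKM} found a PTAS for Steiner tree on planar graphs. Bateni, Hajiaghayi and Marx~\cite{BHM} found one for Steiner forest on planar graphs, on graphs of bounded genus and on graphs of bounded treewidth. A scheme is \emph{efficient} if the exponent of $n$ in its running time is independent of $\eps$. Efficient schemes for Steiner forest are due to Eisenstat, Klein and Mathieu~\cite{EKM} in the planar case and to Feldmann and Lampis~\cite{FL} for bounded treewidth.

All these classes exclude a minor, and it is natural to ask whether that is enough. The planar schemes first compute a \emph{spanner}: a subgraph of length $O_\eps(\OPT)$ that contains a nearly optimal solution. Their remaining steps are available for all minor-free graphs~\cite{DHK}, but the spanner is built by cutting a surface open. Light spanners that preserve distances between \emph{pairs} of terminals exist in minor-free graphs~\cite{BLW,CFKL}. They need not preserve Steiner trees.

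Two lines of work avoid spanners. Cohen-Addad~\cite{CA} gave quasi-polynomial-time schemes for Steiner tree and related problems on minor-free graphs. Very recently, Le~\cite{Le} embedded minor-free graphs stochastically into graphs of treewidth $O(\log n/\eps)$. He deduced a randomized PTAS for Steiner tree, with running time $n^{O(1/\eps)}$. That argument needs an algorithm whose time is single-exponential in the treewidth. Steiner forest is NP-hard at treewidth three~\cite{BHM}, and combining the embedding with~\cite{FL} gives only quasi-polynomial time. To our knowledge, neither a PTAS for Steiner forest nor an efficient PTAS for Steiner tree was known on minor-free graphs. We obtain both.

\subsection{Our results and techniques}

Throughout, $h\ge4$ is fixed, all hidden constants may depend on $h$, and $0<\eps\le1/2$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that finds a $(1+\eps)$-approximate Steiner forest in a $K_h$-minor-free graph in time $2^{\eps^{-O(1)}}n^{O(1)}$.
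\end{theorem}

Thus, if $\mathrm{P}\ne\mathrm{NP}$, Steiner forest has a PTAS on a minor-closed class exactly when the class is not the class of all graphs. The exponential dependence on a power of $1/\eps$ is necessary under the Exponential Time Hypothesis (Section~\ref{sec:kernel}). Both exponents in Theorem~\ref{thm:main} depend on $h$, and we do not optimize them. On planar graphs, \cite{EKM} has a better dependence on $n$.

Let $\St_G(X)$ be the minimum length of a connected subgraph of $G$ containing $X$. Theorem~\ref{thm:main} rests on the following spanner.

\begin{theorem}\label{thm:spanner}
Let $G$ be a connected $K_h$-minor-free graph with positive integer lengths, and let $T$ be a tree in $G$. In time $(\ell(G)/\eps)^{O(1)}$ we can compute a subgraph $H\supseteq T$ such that
\begin{enumerate}
\item $\St_H(X)\le(1+\eps)\St_G(X)$ for every $X\subseteq V(T)$, and
\item $\ell(H)\le\eps^{-O(1)}\ell(T)$.
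\end{enumerate}
\end{theorem}

Such subgraphs are called \emph{banyans}, following Rao and Smith~\cite{RS}. Feldmann and Lampis~\cite{FL} left their existence open even for bounded treewidth. The dependence of the running time on $\ell(G)$ is harmless, since the lengths can be rounded.

Pilipczuk, Pilipczuk, Sankowski and van Leeuwen~\cite{PPSL} proved a planar counterpart of Theorem~\ref{thm:spanner} with additive error. They also gave polynomial kernels for Steiner tree and Steiner forest on graphs of bounded genus, and asked for an extension to excluded minors. Taking $\eps$ very small in Theorem~\ref{thm:spanner} provides it.

\begin{theorem}\label{thm:kernel}
Given an integer $k\ge1$ and a Steiner forest instance on a $K_h$-minor-free graph with unit lengths, we can compute in polynomial time a subgraph with $(k+1)^{O(1)}$ edges that contains an optimal solution whenever the optimum is at most $k$.
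\end{theorem}

The heart of the paper is the construction of \emph{portals} in Section~\ref{sec:portals}. Given a subgraph $U$ and a relative accuracy $\delta$, we find a set of vertices, of size polynomial in $1/\delta$, such that an optimal tree with leaves in $U$ cannot branch $b$ times without passing close to the set. The constant $b$ depends on $h$ alone. Optimal trees therefore break at the portals into parts with boundedly many leaves, and these are easy to preserve.

We find the portals by a branching procedure that follows an unknown optimal tree. It maintains a small subgraph containing the leaves of the tree. If this subgraph cannot be shrunk, the leaves come near many distant points. The excluded minor then yields a bounded number of paths, one of which cuts a substantial piece off the tree. If the subgraph is very small, optimality forces a branch vertex to lie close to it, and we magnify the metric around that vertex. Each halving of the scale multiplies the number of branches by only a constant, in an amortized sense, which gives the polynomial bound. The planar recursion of~\cite{PPSL} has a similar accounting, but our steps use no embedding.

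Section~\ref{sec:spanner} turns the portals into a spanner for one length scale. It then sums over all scales by charging each to the shortening of a tree that stays near the terminals. Section~\ref{sec:ptas} derives Theorems~\ref{thm:main} and~\ref{thm:kernel}.

\section{Basic definitions}\label{sec:defs}

Unless stated otherwise, $G=(V,E)$ is connected and $K_h$-minor-free and has unit lengths. For a subgraph $U$, we write $|U|$ for its number of edges, $\cc(U)$ for its number of components, and $G-U$ for the result of deleting its vertices. Distance in $G$ is denoted by $\dist$. Since $h\ge4$, subdividing edges and attaching pendant edges create no $K_h$ minor.

We also use auxiliary \emph{weightings} $w:E\to(0,1]$, and put
\[
\cost(U)=w(U)+\cc(U).
\]
A ball in $G-S$ is always defined by distances in $G-S$.

\paragraph{Tight trees.}
A tree $F$ in $G$ is \emph{tight} if no connected subgraph with fewer edges contains all its leaves. A \emph{thread} of a tree is a maximal path whose inner vertices have degree two. The threads of a tight tree are shortest paths in $G$. The tree is \emph{anchored} in $U$ if at most four of its leaves lie outside $U$.

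Suppose $F$ is rooted at a non-leaf vertex outside $U$. To \emph{prune} $F$ at $U$ is to delete all proper descendants of vertices of $U$. The non-leaf vertices of the pruned tree avoid $U$ and keep their degrees. Pruning preserves tightness, because the deleted parts are attached at leaves of what remains.

\paragraph{Hubs and mass.}
Fix a weighting, a subgraph $U$ and a number $d\ge1$. Choose a maximal set of vertices of $U$, called \emph{$d$-hubs}, at pairwise $w$-distance more than $2d$ in $U$. In a component with several hubs, each hub starts a path to another, and the initial portions of weight $d$ of these paths are disjoint. Hence there are at most $\cc(U)+w(U)/d$ hubs.

Take a shortest-path forest of $U$ rooted at the hubs, and let $P_u$ be the path from $u$ to its hub. Then $w(P_u)\le2d$. The \emph{mass} $\mu(u)$ is $1$ if $u$ is a hub, the weight of the first edge of $P_u$ if $u$ is any other vertex of $U$, and $0$ outside $U$. Thus $\mu(V)\le(1+1/d)\cost(U)$.

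For a subgraph $S$ and a set $Y\subseteq V$, stop each $P_u$ at its first vertex in $S$, if there is one. Let $U\langle Y,S\rangle$ be the union of $S$ and those stopped paths whose vertices outside $S$ all lie in $Y$. Each component of this graph meets $S$ or contains a hub in $Y$. Therefore
\begin{equation}\label{eq:mass}
\cost(U\langle Y,S\rangle)\le\mu(Y)+\cost(S).
\end{equation}
A vertex $u$ of $U-S$ belongs to $U\langle Y,S\rangle$ whenever $Y$ contains the ball of $w$-radius $2d$ around $u$ in $G-S$.

\paragraph{Ordered partitions.}
Suppose the vertices of an edge-weighted graph are partitioned into linearly ordered \emph{clusters}. Cluster $C'$ is \emph{weakly $r$-reachable} from cluster $C$ if some path of weight at most $r$ from $C$ to $C'$ meets no cluster earlier than $C'$. We use a theorem of Bourneuf and Pilipczuk, which builds on the buffered cop decomposition of Chang et al.~\cite{CCLMST}.

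\begin{theorem}[\cite{BP}]\label{thm:wcol}
Given an edge-weighted $K_h$-minor-free graph and $0<a<r$, we can compute in polynomial time an ordered partition into clusters of diameter at most $a$ such that $O((r/a)^h)$ clusters are weakly $r$-reachable from each cluster.
\end{theorem}

\begin{corollary}[see \cite{BP}]\label{cor:cover}
Given such a graph and $r>0$, we can compute in polynomial time an \emph{$r$-cover}: a family of vertex sets such that each ball of radius $r$ lies in one of the sets, two vertices of the same set are at distance at most $6r$, and each vertex lies in $O(1)$ sets.
\end{corollary}
\begin{proof}
Use clusters of diameter $r/2$. For each cluster $C$, take the union of the clusters from which $C$ is weakly $2r$-reachable. A ball lies in the set of the earliest cluster that it meets.
\end{proof}

\section{Portals for optimal Steiner trees}\label{sec:portals}

This section proves the following theorem.

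\begin{theorem}\label{thm:portals}
There is a constant $b\ge5$ with the following property. Given a subgraph $U$, an integer $L$ and $0<\delta\le1/2$ with $\delta L\ge32$, we can compute, in time polynomial in the input size and $1/\delta$, a set $Z\subseteq V$ with
\[
|Z|\le\delta^{-O(1)}\bigl(|U|/L+\cc(U)\bigr)
\]
for which the following holds. If $F$ is a tight tree anchored in $U$ with $|F|\le L$, and $A$ is a subtree of $F$ with $\sum_{v\in A}\max(\deg_F(v)-2,0)\ge b$, then $\dist(A,Z)\le\delta L$.
\end{theorem}

In Sections~\ref{sec:shrink} and~\ref{sec:hit}, distances and balls refer to a given weighting $w$, and all constructions take polynomial time.

\subsection{Shrinking a subgraph}\label{sec:shrink}

We begin with a separator for balls. Its proof maintains a clique minor, in the manner of Alon, Seymour and Thomas~\cite{AST} and of Plotkin, Rao and Smith~\cite{PRS}.

\begin{lemma}\label{lem:sep}
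Let $\mu$ be a nonnegative measure on $V$, let $R\ge1$, and let $j\ge0$ be a fixed integer. We can compute a subgraph $S$ of cost $O_j(R)$ such that every ball of radius $R$ in $G-S$ has measure at most $2^{-j}\mu(V)$.
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. Let $j=1$. Call a vertex set \emph{heavy} if it has measure more than $\mu(V)/2$ and induces a subgraph of radius at most $R$. Any two heavy sets intersect.

We maintain disjoint, pairwise adjacent, connected subgraphs $S_1,\dots,S_p$, so $p<h$. Each $S_i$ has a \emph{private} heavy set $B_i$, which meets $S_i$ and none of the others. Suppose a heavy set $B$ with centre $x$ avoids them all. For each $i$, walk from $x$ inside $B$ to $B_i$, and then inside $B_i$ towards $S_i$, stopping just before the first vertex of $S_i$. This walk can be chosen of weight at most $3R$, and it avoids $S_1,\dots,S_p$. Let $S_{p+1}$ be the union of $x$ and these walks. Then discard, one at a time, any subgraph that has no private heavy set.

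Discarding does not change which heavy sets are met. So the union of the unmet heavy sets loses the vertex $x$, and the process ends within $|V|$ rounds. Each test amounts to looking for a ball of large measure after deleting all, or all but one, of the $S_i$. At the end, $S=\bigcup_iS_i$ meets every heavy set and has cost $O(R)$.

To pass from $j$ to $j+1$, take the subgraph $S'$ for $j$ and radius $3R$. In $G-S'$ choose a maximal family of disjoint $R$-balls of measure more than $2^{-j-1}\mu(V)$. There are fewer than $2^{j+1}$ of them. For each centre $x$, apply the case $j=1$ to the restriction of $\mu$ to the $3R$-ball around $x$ in $G-S'$. Let $S$ be the union of $S'$ and the resulting subgraphs. An $R$-ball of $G-S$ with measure more than $2^{-j-1}\mu(V)$ would lie in one of these $3R$-balls and carry more than half of its measure. This is impossible.
\end{proof}

The next lemma reduces Theorem~\ref{thm:portals} to subgraphs of constant cost.

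\begin{lemma}\label{lem:local}
There is a constant $g_0$ such that, given $U$, we can compute $O(\cost(U))$ subgraphs of cost at most $g_0$ with the following property. For each vertex $r$ within distance $1$ of $U$, one of them meets every path of weight at most $1$ from $r$ to $U$.
\end{lemma}
\begin{proof}
Let $m=\cost(U)$. If $m\le g_0$, return $U$. Otherwise put $d=\lceil m^{1/4}\rceil$, $R=d^2$ and $s=2d+1$, and let $\mu$ be the mass defined by $d$-hubs. Lemma~\ref{lem:sep} gives $S$ of cost $O(\sqrt m)$ such that every $6R$-ball in $G-S$ has mass at most $\mu(V)/2$. Let $D_1,D_2,\dots$ be an $R$-cover of $G-S$. We first trim it so that its sets barely overlap.

Let $f_i(v)$ be the distance in $G-S$ from $v$ to the complement of $D_i$. As $\theta$ ranges over the multiples of $2s$ in $[2s,R]$, the \emph{shells} $\{v:\theta-s\le f_i(v)<\theta+s\}$ are disjoint subsets of $D_i$. Choose $\theta_i$ whose shell has mass $O(\mu(D_i)/d)$, and put
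\[
D_i'=\{v: f_i(v)\ge\theta_i-s,\ \text{and } f_j(v)<\theta_j+s\text{ for all }j<i\}\subseteq D_i .
\]
For each vertex $x$ of $G-S$ there is a first $i$ with $f_i(x)\ge\theta_i$, and this $D_i'$ contains the $s$-ball around $x$. A vertex that lies in $D_i'$ and in a later trimmed set lies in the chosen shell of $D_i$. Hence both $\mu(V)$ and $\sum_i\mu(D_i')$ are at most some $M=(1+O(1/d))m$.

Each trimmed set has mass at most $M/2$. We can therefore divide these sets into two groups, each with total at most $2M/3$. Let $Y_1,Y_2$ be the unions of the groups, and recurse on $U_i=U\langle Y_i,S\rangle$ for $i=1,2$.

To check the property, suppose that every path in some family of paths from $r$, each of weight at most $1$, meets $U$. If $r\in S$, they all meet $U_1$. Otherwise choose $i$ such that $Y_i$ contains the $s$-ball around $r$ in $G-S$. Each path either meets $S\subseteq U_i$, or lies in $G-S$ and contains a vertex of $U$ whose $2d$-ball lies in $Y_i$. In both cases it meets $U_i$.

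By~\eqref{eq:mass}, if $g_0$ is large enough, then
\[
\cost(U_i)\le0.7m\qquad\text{and}\qquad \cost(U_1)+\cost(U_2)\le(1+O(m^{-1/4}))m .
\]
Costs decrease geometrically along each branch of the recursion, so the product of the factors $1+O(m^{-1/4})$ along a branch is bounded. The returned subgraphs thus have total cost $O(\cost(U))$. We discard the empty ones, and each of the others costs at least $1$.
\end{proof}

\begin{lemma}\label{lem:shrink}
For every fixed $q$ there is a constant $g(q)$ such that the following holds for every fixed $\kappa$. Given $U$ of cost $m\ge g(q)$, we can compute
\begin{itemize}
\item a subgraph $S$ of cost at most $g(q)/4$,
\item a list of $O_\kappa(1)$ subgraphs of cost at most $m/2$, all containing $S$, with $S$ itself among them, and
\item a set of $O_\kappa(1)$ vertices of $G-S$, called \emph{beacons},
\end{itemize}
such that every set $X$ of at most $\kappa$ vertices of $G-S$ satisfies one of the following, with distances taken in $G-S$.
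\begin{enumerate}
\item[(i)] Some listed subgraph contains every vertex of $U-S$ within distance $2$ of $X$.
\item[(ii)] There are $q$ beacons at pairwise distance more than $52$, each within distance $24$ of $X$.
\end{enumerate}
If $q>\kappa$, then (i) always holds.
\end{lemma}

It is essential later that $g(q)$ does not depend on $\kappa$.

\begin{proof}
Let $\mu$ be the mass defined by $1$-hubs, so $\mu(V)\le2m$. By Lemma~\ref{lem:sep}, choose $S$ so that every $76$-ball in $G-S$ has mass at most $m/(8q)$. Its cost is bounded in terms of $q$ and $h$, and we let $g(q)$ be four times this bound.

Take a $4$-cover of $G-S$. Its sets have total mass $O(m)$. Call a set \emph{big} if its mass is at least $m/(16\kappa)$, and choose a beacon in each big set. Pack the other sets greedily into $O(\kappa)$ groups, each of total mass at most $m/(8\kappa)$. List $U\langle Y,S\rangle$ for every union $Y$ of at most $\kappa$ big sets or groups that has $\mu(Y)\le m/4$, including $Y=\emptyset$. By~\eqref{eq:mass}, these subgraphs cost at most $m/2$.

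For each $x\in X$ choose a set $D_x$ of the cover that contains the $4$-ball around $x$. Among the beacons of the big sets $D_x$, take a maximal subset with pairwise distances more than $52$. If it has at least $q$ members, (ii) holds. Otherwise the big sets $D_x$ lie in fewer than $q$ balls of radius $52+24=76$, so their union has mass at most $m/8$. The groups containing the other sets $D_x$ have total mass at most $m/8$. The union $Y$ of these big sets and groups gives (i).

Finally, no vertex is within distance $24$ of two of the beacons in (ii). So (ii) implies $q\le\kappa$.
\end{proof}

\subsection{Trees that come near many distant points}\label{sec:hit}

We now deal with alternative (ii). The ordering step in the proof is the moving-knife argument from fair division.

\begin{lemma}\label{lem:hit}
Let $q=2h-1$. Let $G'$ be a subgraph of $G$ with weightings $w'\le w$, let $W>0$, and let $u_1,\dots,u_q$ have pairwise $w$-distance more than $52$ in $G'$. Let $\mathcal B$ be the family of trees $B\subseteq G'$ that have $w'(B)\le W$ and are within $w$-distance $26$ of every $u_i$ in $G'$. We can compute $O(1)$ paths, each of $w'$-weight at most $W+26$, whose union meets every member of $\mathcal B$.
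\end{lemma}
\begin{proof}
Output each $u_i$ as a one-vertex path, and remove from $\mathcal B$ the trees containing some $u_i$. The $i$th \emph{coordinate} of a tree is its $w$-distance from $u_i$. It takes at most $|V|$ values. A \emph{box} is a subfamily of $\mathcal B$ obtained by restricting each coordinate to an interval. There are at most $|V|^{2q}$ nonempty boxes.

Given a box and a vertex set to be avoided, we can find a member of the box avoiding that set, if there is one. Delete the set and all vertices that are too close to some $u_i$. Then try all choices of one sufficiently close vertex for each $u_i$, and compute a Steiner tree of minimum $w'$-weight for these $q$ vertices~\cite{DW}. The tree found is a union of at most $q$ paths. Its \emph{extension} is obtained by adding, for each $i$, a $w$-shortest path from the tree to $u_i$, called its $i$th \emph{leg}.

For every sequence of at most $h$ boxes, find in this way a tree from each box in turn, avoiding the extensions of the preceding trees, for as long as this is possible. Let $\mathcal L$ be the polynomial-size list of all extensions so obtained. For $\mathcal A\subseteq\mathcal B$, let $\tau(\mathcal A)$ be the least number of members of $\mathcal L$ whose union meets every tree in $\mathcal A$, or $\infty$ if no such choice exists. The function $\tau$ is monotone and subadditive. Put $N=h^{2^q}$. We show that $\tau(\mathcal B)<hN^q$. Exhaustive search in $\mathcal L$ then proves the lemma.

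Suppose otherwise, and start with $N$ copies of the box $\mathcal B$. We process the coordinates one at a time. Assume that all $N$ boxes have $\tau\ge Nt$ before coordinate $i$ is processed. Find the largest value $a$ such that, in some box, the trees with $i$th coordinate at least $a$ have $\tau\ge t$. Restrict that box to these trees and set it aside. Restrict each other box to the trees with $i$th coordinate at most $a$. By the maximality of $a$, the trees removed from it have $\tau<t$. Repeat until all boxes have been set aside. Every box now has $\tau\ge t$, and the boxes are ordered so that the $i$th coordinate never increases from a member of one box to a member of a later box.

After all coordinates are processed, we have $N$ boxes with $\tau\ge h$ and $q$ orders on them. Repeated use of the Erd\H{o}s--Szekeres theorem gives $h$ boxes on which every order equals the first order or its reverse. Since $q=2h-1$, there is a set $I$ of $h$ coordinates whose orders agree. Consider the sequence of these $h$ boxes in that order. Each has $\tau\ge h$, so the construction of $\mathcal L$ produced trees $B_1,\dots,B_h$ from this sequence. They are pairwise disjoint.

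For $i\in I$, let $A_i$ be the union of the $i$th legs of $B_1,\dots,B_h$, each without its endpoint in the tree. The shortened leg of $B_j$ avoids $B_{j'}$ for $j'>j$ by construction. It avoids $B_{j'}$ for $j'\le j$ because its vertices are strictly closer to $u_i$ than $B_{j'}$ is. Each $A_i$ is connected through $u_i$ and is adjacent to every $B_j$. The $A_i$ lie in disjoint balls of radius $26$. We have found a $K_{h,h}$ minor, and hence a $K_h$ minor, a contradiction.
\end{proof}

\subsection{Scale functions}

Fix an integer $g\ge2$, to be chosen in Section~\ref{sec:branch}, and put $\lambda=1/(200g^2)$. A \emph{scale function} is a map $\rho:V\to[1,\infty)$ that changes by at most $\lambda$ along each edge. It defines the weighting
\[
w(uv)=1/\min(\rho(u),\rho(v)).
\]
Along an edge $e$, the value $\ln\rho$ changes by at most $\lambda w(e)$. So if $u$ and $v$ are at $w$-distance at most $t$, then
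\begin{equation}\label{eq:scale}
e^{-\lambda t}\le\rho(v)/\rho(u)\le e^{\lambda t}\qquad\text{and}\qquad\dist(u,v)\le te^{\lambda t}\rho(u).
\end{equation}
We measure the complexity of a tree by
\[
\sigma(F)=\sum_{P\text{ a thread of }F}\min(1,w(P)).
\]
Pruning does not increase $\sigma$, since the threads of the pruned tree lie in distinct threads of $F$.

\begin{lemma}\label{lem:simple}
There is an integer $\sigma_0=O(g^4)$ such that, for every scale function, every tight tree $F$ anchored in a subgraph $U$ of cost at most $g$ has $\sigma(F)\le\sigma_0$.
\end{lemma}
\begin{proof}
Consider the at most $g$ components $K$ of $U$ that contain a leaf of $F$. Let $\rho_K$ be the minimum of $\rho$ on $K$. By~\eqref{eq:scale}, $\rho\le2\rho_K$ on $K$, and so $|K|\le2g\rho_K$.

Let $F_0$ be the minimal subtree containing one leaf of $F$ from each such $K$, together with the leaves outside $U$. It has $O(g)$ threads. A \emph{limb} is a component of $F-F_0$ together with the edge attaching it to $F_0$. Tightness gives the following exchange rule: any set of limbs can be replaced by the components of $U$ containing the leaves of $F$ in those limbs, and this cannot decrease the number of edges.

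Assign each limb to the component $K$ with the largest $\rho_K$ among those containing a leaf of $F$ in the limb. By the exchange rule, the limbs assigned to $K$ have at most $2g^2\rho_K$ edges in total. Hence $\rho_K/2\le\rho\le3\rho_K$ on them, and their total weight is at most $4g^2$.

Fix $K$ and a thread of $F_0$. Let $P$ be the minimal subpath of the thread containing all its vertices at which limbs assigned to $K$ are attached, if there are any. The ends of $P$ are joined through these limbs and $K$, so they are at distance at most $4g^2\rho_K$. A limb attached to $P$ and assigned to $K'$ has $\rho_{K'}\le2(3\rho_K+\lambda|P|)$. Replace $P$ by a shortest path, and replace all limbs attached to its inner vertices by components of $U$. The result is connected and contains all leaves. Therefore
\[
|P|\le4g^2\rho_K+4g^2(3\rho_K+\lambda|P|),
\]
which gives $|P|\le17g^2\rho_K$. It follows that $\rho\ge\rho_K/4$ on $P$ and $w(P)\le68g^2$.

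The limbs and the $O(g^2)$ paths $P$ have total weight $O(g^4)$. The rest of $F$ consists of $O(g^2)$ paths, each contained in a thread of $F$.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $F$ be a tight tree with $\sigma(F)\le s$, where $s\ge1$.
\begin{enumerate}
\item[(a)] For every vertex $o$ and every $R\ge\rho(o)$, at most $6sR$ edges of $F$ have an end $v$ with $\dist(o,v)\le R$.
\item[(b)] A set of leaves at pairwise $w$-distance more than $2$ in $F$ has at most $3s$ members.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a thread \emph{long} if its weight is at least $1$. There are at most $s$ long threads, and the others have total weight at most $s$.

For (a), a long thread is a shortest path, so it contains at most $2R+2\le4R$ of the edges in question. Each edge in question has weight at least $1/(\rho(o)+\lambda R)\ge1/(2R)$, so the other threads contain at most $2sR$ of them.

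For (b), assume that the set has at least two leaves. From each, take the initial portion of weight $1$ of a path to another. These portions are disjoint. At most $2s$ of them contain an end of a long thread. The others lie within the remaining threads, so they number at most $s$.
\end{proof}

For a vertex $o$ with $\rho(o)\ge4$, we \emph{zoom} at $o$ by passing to the scale function
\[
\rho_o(v)=\min\bigl(\rho(v),\ \rho(o)/4+\lambda\dist(o,v)\bigr).
\]
Let $w_o$ be its weighting.

\begin{lemma}\label{lem:zoom}
We have $w\le w_o\le4w$. Every vertex $x$ within $w$-distance $3$ of $o$ has $\rho_o(x)\le\rho(x)/2$. Every tight tree $F$ with $\sigma(F)\le\sigma_0$ under $\rho$ has $w_o(F)\le w(F)+O_g(1)$.
\end{lemma}
\begin{proof}
From $\rho(v)\le\rho(o)+\lambda\dist(o,v)$ we get $\rho_o\ge\rho/4$ and $\rho-\rho_o\le\rho(o)$. This proves the first claim. By~\eqref{eq:scale}, $\dist(o,x)\le4\rho(o)$, so $\rho_o(x)\le(1/4+4\lambda)\rho(o)\le\rho(x)/2$.

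For the last claim, let $v$ be the end of an edge $e$ with the smaller value of $\rho_o$. Then
\[
w_o(e)-w(e)\le\frac1{\rho_o(v)}-\frac1{\rho(v)}\le\frac{\rho(o)}{(\rho(o)/4+\lambda\dist(o,v))^2}.
\]
By Lemma~\ref{lem:regular}(a), the edges of $F$ with $\dist(o,v)\le\rho(o)$ contribute $O_g(1)$ in total. For $i\ge1$, those with $2^{i-1}\rho(o)<\dist(o,v)\le2^i\rho(o)$ contribute $O_g(2^{-i})$.
\end{proof}

\subsection{The branching procedure}\label{sec:branch}

We fix the constants in the following order. All of them depend only on $h$.
\begin{gather*}
q=2h-1,\qquad g=\lceil\max(2,g_0,g(q))\rceil,\qquad \sigma_0\text{ as in Lemma~\ref{lem:simple}},\\
\kappa=12\sigma_0,\qquad g^*=\max(g,g(\kappa+1)),\qquad b=\sigma_0+5 .
\end{gather*}

A \emph{state} is a pair $(U,\rho)$ of a subgraph and a scale function. Its cost $m$ is the cost of $U$ under the weighting of $\rho$. For a state with $g<m\le g^*$, let $t(v)$ be the $w$-distance from $v$ to $U$, rounded down. Put
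\[
t(uv)=\min(t(u),t(v))\qquad\text{and}\qquad w'(e)=4^{-t(e)}w(e).
\]
There is a constant $W$ such that
\begin{equation}\label{eq:discount}
w'(F)\le W\quad\text{for every tight tree $F$ with }\sigma(F)\le4\sigma_0 .
\end{equation}
Indeed, both ends of an edge with $t(e)=j$ are within $w$-distance $j+4$ of one of the at most $g^*$ $1$-hubs of $U$. By~\eqref{eq:scale} and Lemma~\ref{lem:regular}(a), these edges of $F$ have total $w$-weight $O((j+4)e^{2\lambda(j+4)})=O(2^j)$. Multiplying by $4^{-j}$ and summing gives~\eqref{eq:discount}.

A state has the following children, each with a positive integer \emph{price}.
\begin{description}
\item[Zoom.] If $m\le g$, then for each $1$-hub $o$ of $U$ with $\rho(o)\ge\delta L/8$ there is a child $(U,\rho_o)$ of price $1$.
\item[Shrink.] If $m>g$, apply Lemma~\ref{lem:shrink} to $U$ with our $\kappa$. Its first parameter is $q$ if $m\le g^*$, and $\kappa+1$ otherwise. Each listed subgraph $U'$ gives a child $(U',\rho)$ of price $1$.
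\item[Cut.] If $g<m\le g^*$, take $S$ and the beacons from the same application. For every $q$ beacons at pairwise $w$-distance more than $52$ in $G-S$, apply Lemma~\ref{lem:hit} in $G-S$ with $w,w'$ and $W$. Divide each resulting path into subpaths of $w$-weight at most $2$, all but the last of weight at least $1$. Each subpath $Q$ gives a child $(U\cup S\cup Q,\rho)$ of price $1+\min_{v\in Q}t(v)$.
\end{description}

A subpath of price $p$ that is not last has $w'$-weight at least $4^{-p-1}$. So every state has $O(4^p)$ children of price $p$. Consequently, only $2^{O(\Pi)}$ states can be reached from a given state at total price at most $\Pi$.

\begin{proof}[Proof of Theorem~\ref{thm:portals}]
Apply Lemma~\ref{lem:local} to the given subgraph with $w\equiv1/L$. Each subgraph returned, together with $\rho\equiv L$, is an initial state. Generate all states reachable from the initial ones at total price at most $\Pi=C\log(1/\delta)$, where $C$ is a sufficiently large constant.

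Every generated state $(U,\rho)$ has $\delta L/32\le\rho\le L$, and its cost is at most $\max(4g,\,g^*+g/4+3)$. Thus $U$ has $O(L)$ edges and $O(1)$ components. Choose $O(1/\delta)$ vertices such that every vertex of $U$ is within distance $\delta L/2$ of one of them. Let $Z$ consist of the chosen vertices of all generated states. The bounds on size and time follow.

Let $F$ and $A$ be as in the theorem. Choose at most $b$ vertices of $A$, called \emph{targets}, that have degree at least three and satisfy $\sum(\deg_F(v)-2)\ge b$. Replace $A$ by the minimal subtree containing the targets, and root $F$ at a target. Call a state \emph{successful} if $\dist(A,U)\le\delta L/2$. It suffices to reach a successful state at total price $O(\log(1/\delta))$.

We prune $F$ as we go. At every unsuccessful state we maintain:
\begin{quote}
$F$ is tight and anchored in $U$, it contains $A$ with all degrees unchanged, and $\sigma(F)\le4\sigma_0$.
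\end{quote}
Initially $F$ has more than four leaves, so it meets the given subgraph. Start at the state that Lemma~\ref{lem:local} provides for the root. If it is unsuccessful, prune $F$ at its subgraph. The invariant then holds by Lemmas~\ref{lem:local} and~\ref{lem:simple}, and $w(F)\le1$. From an unsuccessful state we move as follows.

\medskip\noindent\emph{Case 1: $m\le g$.}
By Lemma~\ref{lem:simple}, $\sigma(F)\le\sigma_0$. Let each non-leaf vertex of $F$ prefer one of its children. From each target, start a path through each non-preferred child and follow preferred children down to a leaf. This gives at least $b$ edge-disjoint paths ending at distinct leaves, each a union of threads. At most $\sigma_0$ of them have weight $1$ or more, and at most four end outside $U$. Hence some target $x$ is within $w$-distance $1$ of $U$, and so within $w$-distance $3$ of a $1$-hub $o$.

The state is unsuccessful, so $\delta L/2<\dist(x,o)\le4\rho(o)$. Thus the zoom at $o$ is a child, and we move to it. By Lemma~\ref{lem:zoom}, the invariant is preserved, $\rho(x)$ is at least halved, and $w(F)$ grows by $O(1)$.

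\medskip\noindent\emph{Case 2: $m>g$.}
If $S$ meets $A$, the child $(S,\rho)$ is successful. Otherwise prune $F$ at $U\cup S$. Among its leaves in $U-S$, take a maximal set $X$ with pairwise $w$-distance more than $2$ in $F$. By Lemma~\ref{lem:regular}(b), $|X|\le\kappa$. The non-leaf vertices of $F$ avoid $S$, so every leaf in $U-S$ is within $w$-distance $2$ of $X$ in $G-S$.

If alternative (i) of Lemma~\ref{lem:shrink} holds, then $F$ is anchored in a listed subgraph, and we move to that child.

Otherwise $m\le g^*$, and alternative (ii) supplies $q$ beacons. Let $B$ consist of the vertices of $F$ that have a descendant leaf in $U-S$ at $w$-distance at least $1$ along $F$. Two vertices of $X$ are more than $4$ apart in $G-S$, so $B$ contains the root. It is closed under taking ancestors and contains no leaf, so it forms a tree in $G-S$. Each vertex of $X$ is within $w$-distance $2$ of $B$ along $F$. Hence each of the $q$ beacons is within $w$-distance $26$ of $B$ in $G-S$. Also $w'(B)\le W$ by~\eqref{eq:discount}.

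By Lemma~\ref{lem:hit}, the subpath $Q$ of some cut child contains a vertex $v\in B$. We move to this child. Let $P$ be a path of weight at least $1$ from $v$ down to a leaf in $U$. The price is at most $1+t(v)\le1+w(P)\le2w(P)$. If $Q$ meets $A$, the child is successful. Otherwise prune $F$ at $Q$. This preserves the invariant and removes all edges of $P$.

\medskip
It remains to add up the prices. Each zoom halves $\rho$ at a target, so there are $z\le b\log_2(32/\delta)$ zooms. The weight $w(F)$ starts at no more than $1$ and grows by $O(z)$ in total. Each cut costs at most twice the weight it removes, except that a final cut costs at most twice the weight that remains. So the cuts have total price $O(1+z)$. Each zoom or cut increases the cost of the state by $O(1)$, and each shrink decreases it by at least $1$. So there are $O(1+z)$ shrinks. The walk must therefore reach a successful state, at total price $O(\log(1/\delta))$.
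\end{proof}

\section{Constructing the spanner}\label{sec:spanner}

We prove Theorem~\ref{thm:spanner} in three steps. We first preserve trees with boundedly many terminals, then trees with many terminals at one scale, and finally trees at all scales. The constructions take time polynomial in the size of the graph and in the parameters $k$, $1/\delta$ and $1/\eps$.

\subsection{Few terminals}

The next lemma is a metric version of closure arguments used for kernels on sparse graphs; compare~\cite{EKMPS}.

\begin{lemma}\label{lem:few}
Let $s$ be a constant. Given $N\subseteq V$, $r\ge1$ and $0<\delta\le1/2$, we can compute a subgraph $H$ with $|H|\le\delta^{-O(1)}r|N|$ such that $\St_H(X)\le\St_G(X)+O(\delta r)$ for all $X\subseteq N$ with $|X|\le s$ and $\St_G(X)\le r$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:wcol} with $a=\delta r$, and choose a centre in each cluster. Below, ``reachable'' means weakly $r$-reachable. A cluster is \emph{relevant} if it is reachable from a cluster meeting $N$. Join each vertex of $N$ to its centre by a shortest path. For each relevant cluster and each set of at most $s$ clusters reachable from it, add an optimal Steiner tree for their centres, provided that it has at most $(s+1)r$ edges. The size bound follows from Theorem~\ref{thm:wcol}.

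Let $F$ be an optimal tree for $X$, and compare vertices by the order of their clusters. Call $v\in F$ a \emph{record} if it is an earliest vertex on the path $F[x,v]$ for some $x\in X$. Vertices of $X$ are records, and records lie in relevant clusters. If $u$ is a record and $v$ is an earliest vertex on $F[u,v]$, then $v$ is a record.

The vertices of $X$ and the vertices of degree at least three divide $F$ into at most $2s$ paths. On each of these paths that contains a record, mark the first record, the last record, and an earliest vertex of the subpath joining them. All marked vertices are records. Cutting $F$ at them gives $O(s)$ subtrees. Each has at most $s$ leaves, and all its leaves are marked.

We claim that in each subtree the clusters of all leaves are reachable from the cluster of one leaf. This is clear for a subtree lying between two marks on the same path. In any other subtree, only the leaves are records. Let $u$ be a latest leaf and $v$ any other leaf. An earliest vertex of $F[u,v]$ is a record, so it is an end of this path. Hence $v$ is an earliest vertex of the path, which proves the claim.

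We can therefore replace each subtree by a tree of $H$ on the centres of the clusters of its leaves, at an extra length of at most $s\delta r$. These trees form a connected graph, to which we join the vertices of $X$.
\end{proof}

\subsection{Many terminals at one scale}

\begin{lemma}\label{lem:onescale}
Let $k\ge2$ and $L$ be powers of two, and let $0<\delta\le1/(4b)$ satisfy $\delta L\ge32k$. Given a subgraph $U$, we can compute a subgraph $H$ with
\[
|H|\le\delta^{-O(1)}(\log_2k)^2\bigl(|U|+L\cc(U)\bigr)
\]
such that $\St_H(X)\le\St_G(X)+O(\delta L\log k)$ for all $X\subseteq V(U)$ with $|X|\le k$ and $\St_G(X)\le L$.
\end{lemma}
\begin{proof}
Let $r$ range over the powers of two from $L/k$ to $2L$. Let $G^+$ be $G$ with four pendant edges added at every vertex. For each $r$, apply Theorem~\ref{thm:portals} in $G^+$ to $U$, $r$ and $\delta$. Replace added vertices by their neighbours, discard the vertices at distance more than $2r$ from $U$, and call the result $Z_r$.

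Join all vertices of all sets $Z_r$ to $U$ by shortest paths, obtaining $U'$. Then $\cc(U')\le\cc(U)$ and $|U'|\le\delta^{-O(1)}(\log_2k)(|U|+L\cc(U))$. For each $r$, choose a set $N_r$ of at most $\cc(U')+2|U'|/(\delta r)$ hubs such that every vertex of $U'$ is within distance $\delta r$ of $N_r$ in $U'$. Let $H$ be the union of $U'$ and the subgraphs given by Lemma~\ref{lem:few} for $N_r$, $2r$, $\delta$ and $s=b+1$. The size bound follows.

Take an optimal tree for $X$ and cut it at the vertices of $X$. This gives fewer than $k$ tight trees with leaves in $U$. We show how to cut each of them further near portals.

\paragraph{A hierarchy of pieces.}
Let $F$ be one of the tight trees. Represent each of its vertices of degree $j\ge3$ by a tree of $j-2$ \emph{nodes} of degree three, joined by \emph{links} of length zero. The threads of $F$ are the other links. There are at most $k$ nodes over all the trees.

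We recursively divide $F$ into \emph{pieces}, until each piece has at most one node. A piece is divided at one end of a link joining two of its nodes, and this gives each side a new \emph{free end}. If the piece has four free ends, choose a link that separates two of them from the other two. If it has fewer, choose a link that leaves at most three quarters of the nodes on each side. Such links exist because the nodes have degree three. No piece has more than four free ends, and the recursion has depth $O(\log k)$.

For a piece $Q$, let $Q^+\subseteq G^+$ be obtained by adding a separate pendant edge at each free end. The tree $Q^+$ is anchored in $U$. It is tight, since a shorter connection of its leaves would shorten $F$. Let $r(Q)$ be the least of our values $r$ with $r\ge|Q|+4$. Then $r(Q)\le2|Q|+L/k$. Pieces at the same depth are edge-disjoint, and there are $O(k)$ pieces. Summing over the pieces of all the tight trees gives
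\begin{equation}\label{eq:pieces}
\sum_Qr(Q)=O(L\log k).
\end{equation}

\paragraph{Cutting near portals.}
Consider a connected set $A$ of $b$ nodes, and let $Q$ be the last piece containing it. The link at which $Q$ is divided joins two nodes of $A$. The links joining nodes of $A$ form a subtree of $Q^+$ to which Theorem~\ref{thm:portals} applies. So one of these links has a vertex within distance $\delta r(Q)$ of $Z_{r(Q)}$. (The portal was not discarded, because $Q^+$ has a leaf in $U$.) Mark this link, and record the vertex and the portal. Do this for every $A$, keeping just one record for each marked link.

A piece $Q$ accounts only for links within $b$ steps of its dividing link, and there are $O(1)$ such links. By~\eqref{eq:pieces}, the distances from the recorded vertices to their portals sum to $O(\delta L\log k)$.

Cut each marked link at its recorded vertex, and join both sides to the portal. No resulting part has $b$ nodes, so each has at most $b+1$ ends. The ends of the parts form $O(k)$ sets $X_j\subseteq V(U')$. These sets are the edges of a connected hypergraph containing $X$, and
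\[
\sum_j\St_G(X_j)\le\St_G(X)+O(\delta L\log k).
\]
Moreover, $\St_G(X_j)\le L+2(b+1)\delta L\le2L$ for each $j$. Take the least $r\ge\St_G(X_j)$, and move the vertices of $X_j$ along $U'$ to $N_r$. The moved set has a Steiner tree of length at most $2r$. Lemma~\ref{lem:few} now gives
\[
\St_H(X_j)\le\St_G(X_j)+O(\delta)\bigl(\St_G(X_j)+L/k\bigr).
\]
Summing over $j$ completes the proof.
\end{proof}

\subsection{All scales}

Applying Lemma~\ref{lem:onescale} to the whole tree $T$ at every scale would cost a factor equal to the number of scales. We apply it only where the tree can be shortened, and charge the cost to the shortening. Charging to a potential that falls from scale to scale is familiar from light spanners~\cite{BLW}.

\begin{lemma}\label{lem:shorten}
Given a tree $T$ in $G$ and an integer $L\ge1$, we can compute a subgraph $U\subseteq T$ and a tree $T'$ in $G$ such that $\Gamma=|T|-|T'|$ is nonnegative and the following hold.
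\begin{enumerate}
\item[(a)] $|U|+L\cc(U)+|E(T')\setminus E(T)|=O((\Gamma+L)/\eps)$.
\item[(b)] If $X\subseteq V(T)$ and $\St_G(X)\le L$, then $X\subseteq V(U)$ or $\St_T(X)\le\St_G(X)+4\eps L$.
\item[(c)] Every vertex of $T$ is within distance $5L$ in $T$ of a vertex of $T'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Root $T$. Let $T_0$ be the subtree formed by the root and all vertices with a descendant at distance at least $L$ in $T$. Call the branches of $T$ outside $T_0$ \emph{hairs}, and let $\Gamma_0=|T|-|T_0|$ be their total length. Each vertex $x$ is within distance $L$ of its nearest vertex $\pi(x)$ of $T_0$ along $T$.

Each non-root leaf of $T_0$ carries at least $L$ edges of hair. So $T_0$ has $O(1+\Gamma_0/L)$ threads and $O(1+\Gamma_0/L)$ vertices of degree other than two. We call these vertices \emph{special}.

The \emph{zone} of $p\in T_0$ is the set of vertices within distance $4L$ of $p$ in $T_0$. Call $p$ \emph{hairy} if the hairs attached to its zone have total length at least $\eps L$. Call $p$ \emph{bent} if it has a \emph{partner} $\bar p\in T_0$ with
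\[
\dist(p,\bar p)\le3L\qquad\text{and}\qquad\dist_T(p,\bar p)>\dist(p,\bar p)+\eps L .
\]
Consider the vertices at $T_0$-distance more than $12L$ from all special vertices. Among them choose a maximal set $P_1$ of hairy vertices with pairwise $T_0$-distance more than $8L$. Choose a maximal set $P_2$ of bent vertices in the same way. Within each set the zones are disjoint paths. In particular, $|P_1|\le\Gamma_0/(\eps L)$.

Let $U$ consist of the balls in $T_0$ of radius $16L$ around special vertices and of radius $12L$ around $P_1\cup P_2$, with all hairs attached to them. Then $U$ contains the zone of every special, hairy or bent vertex, and
\begin{equation}\label{eq:U}
|U|+L\cc(U)=O(L+\Gamma_0/\eps+L|P_2|).
\end{equation}

To prove (b), suppose that some $x\in X$ lies outside $U$. The zone of $\pi(x)$ then contains no special, hairy or bent vertex, and so it is a path. For each $x'\in X$ we have $\dist(\pi(x),\pi(x'))\le3L$. Since $\pi(x)$ is not bent, $\pi(x')$ lies in its zone. The hairs attached to the zone have total length less than $\eps L$. Let $\pi(x_1)$ and $\pi(x_2)$ be the extreme projections of $X$ on this path. Since $\pi(x_1)$ is not bent,
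\[
\St_T(X)\le\dist_T(\pi(x_1),\pi(x_2))+\eps L\le\dist(\pi(x_1),\pi(x_2))+2\eps L\le\dist(x_1,x_2)+4\eps L .
\]
As $\dist(x_1,x_2)\le\St_G(X)$, this proves (b).

To construct $T'$, fix a partner for each $p\in P_2$. Draw an arc from $p$ to a different $p'\in P_2$ if $\bar p$ lies in the zone of $p'$. Out-degrees are at most one, so the underlying graph is $3$-colourable. Take an independent set $P$ with $|P|\ge|P_2|/3$.

Regard $T_0$ as an abstract tree and process the vertices $p\in P$ in turn. Add a new copy of a shortest path in $G$ from $p$ to $\bar p$. Delete the first $\min(4L,\dist_T(p,\bar p))$ edges of the tree path that joined $p$ to $\bar p$ before this addition, along with the vertices between those edges. By independence, $\bar p$ is still present and the zone of $p$ is untouched when $p$ is processed. The deleted path lies in this zone, so the result is a tree. Its length has decreased by at least $\eps L$.

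Let $T'$ be a spanning tree of the image in $G$ of the final tree. Then $\Gamma\ge\Gamma_0+\eps L|P_2|/3$, and $T'$ has at most $3L|P_2|$ edges outside $T$. With~\eqref{eq:U}, this proves (a). Each deleted vertex of $T_0$ is within distance $4L$ in $T$ of a vertex of $P$, and the vertices of $P$ survive. This proves (c).
\end{proof}

We also need the theorem of Borchers and Du on restricted Steiner trees.

\begin{theorem}[\cite{BD}]\label{thm:BD}
For every vertex set $X$ in a connected edge-weighted graph and every integer $j\ge1$, there is a connected hypergraph on $X$ whose edges $X_i$ have at most $2^j$ vertices and satisfy $\sum_i\St_G(X_i)\le(1+1/j)\St_G(X)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
Assume $n\ge2$ and put $k=\min(2^{\lceil1/\eps\rceil},2^{\lceil\log_2n\rceil})$. By Theorem~\ref{thm:BD}, it suffices to achieve ratio $1+O(\eps)$ for sets of at most $k$ vertices, and then to rescale $\eps$.

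Put $\delta=\eps^2/(4b)$, so that $\delta\log k=O(\eps)$. Let $L_0$ and $M$ be the least powers of two with $L_0\ge32k/\delta$ and $M\ge10k/\eps$. Replace each edge $e$ by a path of $L_0\ell(e)$ unit edges. Since $k\le2n$, the new graph has size $(\ell(G)/\eps)^{O(1)}$. We work in it, and at the end keep those original edges whose entire paths belong to $H$. This loses no minimal tree connecting original vertices.

The \emph{scales} are the powers of two between $L_0$ and $4|T|$. Divide them into $\log_2M=O(1/\eps)$ \emph{chains}, in which consecutive scales differ by a factor $M$. Begin with $H=T$. For each chain, start with $T$ as the current tree and process its scales $L$ in increasing order:
\begin{enumerate}
\item Apply Lemma~\ref{lem:shorten} to the current tree, obtaining $U$ and $T'$.
\item Add to $H$ the tree $T'$ and the subgraph given by Lemma~\ref{lem:onescale} for $U$, $L$, $k$ and $\delta$.
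\item Make $T'$ the current tree.
\end{enumerate}
The current tree is always in $H$, so one scale adds $\eps^{-O(1)}(\Gamma+L)$ edges. In each chain, the values $\Gamma$ sum to at most $|T|$ and the scales sum to $O(|T|)$. Hence $|H|\le\eps^{-O(1)}|T|$.

Let $X$ be a set of original vertices of $T$ with $2\le|X|\le k$. Choose the scale $L$ with $L/4<\St_G(X)\le L/2$, and let $T_L$ be the current tree when $L$ is processed. The earlier scales of its chain sum to at most $2L/M$. By Lemma~\ref{lem:shorten}(c), each vertex of $X$ is thus within distance $10L/M\le\eps L/k$ of $T_L$ in $H$. Moving these vertices to $T_L$ gives a set $X'$ with
\[
\St_G(X')\le\St_G(X)+\eps L\le L\qquad\text{and}\qquad\St_H(X)\le\St_H(X')+\eps L .
\]
Lemmas~\ref{lem:shorten}(b) and~\ref{lem:onescale} give $\St_H(X')\le\St_G(X')+O(\eps L)$. Therefore $\St_H(X)\le(1+O(\eps))\St_G(X)$.
\end{proof}

\section{The approximation scheme for minor-free Steiner forest}\label{sec:ptas}

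With the spanner in hand, the algorithm follows the framework of~\cite{BHM}. It uses three known results: prize-collecting clustering, contraction decomposition, and the efficient scheme for bounded treewidth.

\begin{theorem}[\cite{BHM}]\label{thm:cluster}
For any graph $G$ and demands $\DD$, we can compute in polynomial time a partition of $\DD$ into sets $\DD_i$ and trees $T_i$ containing the terminals of $\DD_i$, such that $\sum_i\ell(T_i)\le(4/\eps+2)\OPT_\DD(G)$ and $\sum_i\OPT_{\DD_i}(G)\le(1+\eps)\OPT_\DD(G)$.
\end{theorem}

\begin{theorem}[\cite{DHK}]\label{thm:contract}
For $p\ge2$, the edges of a $K_h$-minor-free graph can be partitioned in polynomial time into $p$ classes such that contracting any one class leaves a graph of treewidth $O(p)$.
\end{theorem}

\begin{theorem}[\cite{FL}]\label{thm:tw}
On graphs of treewidth $p$, a $(1+\eps)$-approximate Steiner forest can be found in time $2^{O((p^2/\eps)\log(p/\eps))}n^{O(1)}$.
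\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute a $2$-approximate solution~\cite{AKR}, of length $\Lambda$. If $\Lambda=0$, return it. Otherwise delete the edges longer than $\Lambda$, and replace each remaining length $\ell(e)$ by $\lfloor n\ell(e)/(\eps\Lambda)\rfloor+1$. Measured in the original units, this increases the length of any forest by at most $\eps\Lambda$. So we may assume that the lengths are positive integers of size $O(n/\eps)$. Treating components separately, we may also assume that $G$ is connected. Write $\OPT=\OPT_\DD(G)$.

Apply Theorem~\ref{thm:cluster}, then apply Theorem~\ref{thm:spanner} to each tree $T_i$. Let $H$ be the union of the spanners, so $\ell(H)\le\eps^{-O(1)}\OPT$. In an optimal forest for $\DD_i$, the terminals of each component form a subset of $V(T_i)$. Replacing each component by a tree of $H$ shows that $\OPT_\DD(H)\le(1+\eps)^2\OPT$.

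Choose $p=\eps^{-O(1)}$ large enough that $\ell(H)/p\le\eps\OPT$. Apply Theorem~\ref{thm:contract} to $H$, and contract the shortest class $E^*$. Contraction does not increase the optimum. Solve the contracted instance by Theorem~\ref{thm:tw}, add $E^*$, and take a spanning forest. The result satisfies all demands and has length at most $((1+\eps)^3+\eps)\OPT$.

The use of Theorem~\ref{thm:tw} takes time $2^{\eps^{-O(1)}}n^{O(1)}$, and the other steps take time $(n/\eps)^{O(1)}$. Rescaling $\eps$ completes the proof.
\end{proof}

\subsection{Polynomial kernels and the dependence on the accuracy}\label{sec:kernel}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
We may assume that $k\le n$ and that each demand has two distinct vertices. Compute a $2$-approximate forest without isolated vertices. If it has more than $2k$ edges, the optimum exceeds $k$ and there is nothing to prove. Otherwise it has at most $2k$ components. As long as two components are at distance at most $k$, join a closest pair by a shortest path. We obtain a forest with $O(k^2)$ edges.

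Apply Theorem~\ref{thm:spanner} with $\eps=1/(k+1)$ to each tree of this forest, within its component of $G$. The union $H$ of the spanners has $(k+1)^{O(1)}$ edges. Suppose an optimal solution has at most $k$ edges, and let $X$ be the set of terminals in one of its components. The vertices of $X$ are at pairwise distance at most $k$, so they lie in one tree of our forest. Hence $\St_H(X)\le(1+\eps)\St_G(X)<\St_G(X)+1$. Both lengths are integers, so they are equal, and $H$ contains an optimal solution.
\end{proof}

The same choice of $\eps$ shows that Theorem~\ref{thm:main} has the right kind of dependence on the accuracy. Under the Exponential Time Hypothesis, no algorithm decides in time $2^{o(k)}n^{O(1)}$ whether a planar instance has a Steiner forest with at most $k$ edges~\cite{PPSL}. A $(1+1/(k+1))$-approximation decides this. So, under that hypothesis, no approximation scheme runs in time $2^{o(1/\eps)}n^{O(1)}$, even on planar graphs.

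\end{document}
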